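\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{THM}{Theorem}
\newtheorem{PRP}{Proposition}
\newtheorem{LEM}{Lemma}
\newtheorem{COR}{Corollary}
\newtheorem{REM}{Remark}
\newtheorem{OP}{Open Problem}
\numberwithin{equation}{section}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\vep}{\varepsilon}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\err}{err}

\begin{document}

\title{Fluctuations of the random walk on the exclusion process at the critical density}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The random walk on the simple symmetric exclusion process has non-zero speed and Gaussian fluctuations at every particle density other than a critical value $\rho_c$. It has been an open problem whether the critical walk can be subdiffusive, as it is when the particles do not move. We show that its fluctuation exponent is never below $1/2$: for all parameter values, its displacement after $n$ steps is at least $n^{1/2-o(1)}$ with probability bounded away from zero. In the symmetric case we also prove an upper bound $n^\gamma$ with $\gamma<1$, and show that the speed is H\"older continuous at $\rho_c$. The proofs adapt a comparison with greedy paths that Beaton, Holmes and Huang used for the half-orthant model.
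\end{abstract}

\section{Introduction and main results}

The random walk on the exclusion process models a particle carried by a slowly mixing fluid. Fix $\nu>0$, $\rho\in(0,1)$ and $0<p_\circ<p_\bullet<1$. Let $(\eta_0(x))_{x\in\Z}$ be i.i.d.~Bernoulli$(\rho)$ variables. Each edge of $\Z$ has an independent Poisson clock of rate $\nu/2$, and when this clock rings the values at the two ends of the edge are swapped. This defines the stationary \emph{exclusion process} $(\eta_t)_{t\ge0}$. The walk $(X_n)_{n\ge0}$ starts at $0$. At time $n$ it steps right with probability $p_\bullet$ if $\eta_n(X_n)=1$ and with probability $p_\circ$ if $\eta_n(X_n)=0$. Otherwise it steps left. We write $\P$ for the joint law of $(\eta,X)$, and set $X_n^*=\max_{k\le n}|X_k|$.

Hil\'ario, Kious and Teixeira \cite{HKT} proved that $X_n/n\to v(\rho)$ almost surely for all but at most two values of $\rho$, with a central limit theorem when the speed is non-zero (see also \cite{HS}). Conchon-Kerjan, Kious and Rodriguez \cite{CKR} proved that $v$ is strictly increasing. Hence there is a single $\rho_c\in[0,1]$ such that these limit theorems hold for all $\rho\ne\rho_c$, with $v<0$ below $\rho_c$ and $v>0$ above it. In the \emph{symmetric case} $p_\circ=1-p_\bullet$ one has $\rho_c=1/2$, and at this density the walk is recurrent, $v(1/2)=0$, and $X$ has the same law as $-X$. For laws of large numbers in related environments see e.g.~\cite{ABHS,BHT,CP}.

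This paper concerns the size of $X_n$ at $\rho_c$. When $\nu=0$ the recurrent walk is that of Sinai \cite{Sinai}, and traps keep it at distance of order $(\log n)^2$. When $\nu>0$ a trap of width $L$ still survives for a time of order $L^2$, and simulations of Avena and Thomann \cite{AT} suggested that non-diffusive regimes persist. Huveneers \cite{Huv} predicts, for a closely related model, that the displacement is of order $\sqrt n$ up to logarithmic factors. In \cite[Section 1.2.2]{CKR} it is asked whether the critical walk is subdiffusive, diffusive or superdiffusive, and a rigorous bound in either direction is posed as an open problem. It is also asked there whether $v$ is continuous, or H\"older continuous, at $\rho_c$. This was left open even in the symmetric case.

The closest earlier results that we know of are perturbative. Baldasso, Hil\'ario, Kious and Teixeira \cite{BHKT} give a lower bound on the fluctuations of symmetric walks that are weakly coupled to a positively associated, mixing environment. Their examples are Gaussian fields and confetti percolation. Jara and Menezes \cite{JM} prove an invariance principle on the exclusion process when the parameters are rescaled with the observation time.

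We first rule out a subdiffusive exponent. No symmetry or smallness assumption is needed, and in particular the result applies at $\rho=\rho_c$.

\begin{THM}\label{thm:lower}
Fix $\nu>0$, $\rho\in(0,1)$ and $0<p_\circ<p_\bullet<1$.
\begin{itemize}
\item[(a)] For every $\vep>0$ and all sufficiently large $n$,
\[\P\big(|X_n|\ge n^{1/2-\vep}\big)\ge\frac1{40}.\]
\item[(b)] Almost surely, $\displaystyle\liminf_{n\to\infty}\frac{\log X_n^*}{\log n}\ge\frac12$.
\end{itemize}
\end{THM}

According to the prediction of \cite{Huv}, the exponent $1/2$ cannot be improved. The next theorem gives a bound in the other direction, and answers the question about continuity in the symmetric case.

\begin{THM}\label{thm:upper}
There is an absolute constant $\gamma<1$ with the following property. For every $\nu>0$ and $p_\bullet=1-p_\circ\in(1/2,1)$ there exists $C<\infty$ such that
\begin{itemize}
\item[(a)] if $\rho=1/2$ then $\E[(X_n^*)^2]\le Cn^{2\gamma}$ for all $n$;
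\item[(b)] $|v(\rho)|\le C|\rho-1/2|^{2(1-\gamma)/\gamma}$ for all $\rho\in(0,1)$.
\end{itemize}
\end{THM}

Since $\E[X_n]=0$ at the symmetric critical point, the two theorems combine as follows.

\begin{COR}
If $p_\circ=1-p_\bullet$ and $\rho=1/2$ then $n^{1-o(1)}\le\Var(X_n)\le Cn^{2\gamma}$.
\end{COR}

Our starting point is the \emph{westernisation} argument of Beaton, Holmes and Huang \cite[Lemma 7 and the proof of Theorem 2(d)(ii)]{BHH}. They consider paths for which only the steps in one direction have to agree with the environment, and show that a greedy path stays ahead of all of these. They then sum over the few exceptional steps of the greedy path, instead of over all paths. In our space-time picture the greedy path is the walk itself. The first half of their idea lets us describe a large displacement by an event that is both local and increasing. We use this to show that a rare displacement is unlikely to be undone later (Lemma \ref{lem:rare}). The second half gives the recursion behind Theorem \ref{thm:upper} (Lemma \ref{lem:greedy}).

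As far as we know, Lemmas \ref{lem:rare} and \ref{lem:range} and the argument of Section \ref{sec:var} are new. The ordering of coupled walks and the lateral decoupling of Lemma \ref{lem:lateral} are standard (see \cite{BHT,HKT}). Positive correlations were used to bound fluctuations from below in \cite{BHKT}, and Lemma \ref{lem:stall} is a quantitative form of the trapping argument of \cite{BHT}.

\begin{REM}
\emph{We do not decide between diffusive and superdiffusive behaviour, and our value of $\gamma$ is very close to $1$. Theorem \ref{thm:lower} also leaves room for subpolynomial corrections to $\sqrt n$.}
\end{REM}

Section \ref{sec:open} lists some questions that remain. Theorem \ref{thm:lower} is proved in Section \ref{sec:lower}, and Theorem \ref{thm:upper} in Section \ref{sec:upper}.

\section{Open problems}\label{sec:open}

Putting $\gamma=1/2$ in Theorem \ref{thm:upper}(b) would give the exponent $2$, in line with the quadratic response predicted in \cite{Huv}.

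\begin{OP}
Does Theorem \ref{thm:upper} hold for every $\gamma>1/2$?
\end{OP}

Our proof of Theorem \ref{thm:lower} uses compactness, and gives no rate.

\begin{OP}
Prove that $\Var(X_n)\ge cn$ at $\rho_c$, for some $c>0$.
\end{OP}

Symmetry enters the proof of Theorem \ref{thm:upper} only through the bounds $\P(X_t\le0)\ge1/2$ and $\P(X_t\ge0)\ge1/2$.

\begin{OP}
Extend Theorem \ref{thm:upper} to all $p_\circ,p_\bullet$ for which $\rho_c\in(0,1)$.
\end{OP}

\section{Proof of Theorem \ref{thm:lower}}\label{sec:lower}

Constants $c,C$ may depend on $\nu,\rho,p_\circ,p_\bullet$ and may change from line to line. For $y>0$ let
\[T(y)=\inf\{t\in\Z_+:\P(|X_t|\ge y)>1/10\}.\]
This is non-decreasing in $y$, and $T(y)=T(\lceil y\rceil)$. Most of the section is spent on the following bound, from which the theorem is deduced in Section \ref{sec:cons}.

\begin{PRP}\label{prp:T}
$T(y)\le y^{2+o(1)}$ as $y\to\infty$.
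\end{PRP}

\subsection{Good paths}

Let $(U_{x,s})_{x\in\Z,s\in\Z_+}$ be i.i.d.~uniform variables on $[0,1]$, independent of $\eta$. The \emph{arrow} at $(x,s)$ points right if $U_{x,s}\le p_\circ+(p_\bullet-p_\circ)\eta_s(x)$, and left otherwise. The law of the arrows is invariant under shifts of space and time. Let $(X^{x,s}_t)_{t\ge s}$ be the path that starts at $x$ at time $s$ and follows the arrows. We take $X=X^{0,0}$. A function of the arrows is \emph{increasing} if it does not decrease when left arrows are turned to the right.

Reflecting space and exchanging particles with holes gives the same model with $(\rho,p_\circ,p_\bullet)$ replaced by $(1-\rho,1-p_\bullet,1-p_\circ)$. Each general statement below therefore has a \emph{mirror image}, with left and right exchanged.

Following \cite{BHH}, call a nearest-neighbour path $(\Gamma_t)_{s\le t\le s'}$ \emph{good} if each of its steps to the right follows an arrow. Its steps to the left are unconstrained.

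\begin{LEM}\label{lem:order}
If $\Gamma$ is good and $x-\Gamma_s$ is even and non-negative, then $X^{x,s}_t\ge\Gamma_t$ for all $t\in[s,s']$.
\end{LEM}

\begin{proof}
The difference $X^{x,s}_t-\Gamma_t$ is even and changes by at most $2$ at each step. When it is zero the two paths see the same arrow, so if $\Gamma$ steps right then so does $X^{x,s}$.
\end{proof}

It follows that $X_t^{x,s}$ is increasing, and that arrow-following paths at even distance keep their order. For real $y$, let $\lceil y\rceil_s$ be the least integer that is at least $y$ and has the parity of $s$. Define
\[D_{s,t}(y)=X_t^{\lceil y\rceil_s,s}-\lceil y\rceil_s .\]
Then $D_{s,t}(y)$ has the law of $X_{t-s}$, and by Lemma \ref{lem:order},
\begin{equation}\label{chain}
X_s\ge y\quad\Longrightarrow\quad X_t\ge y+D_{s,t}(y).
\end{equation}

We will only need positive correlations between the past and the future.

\begin{LEM}\label{lem:fkg}
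Let $f$ and $h$ be bounded increasing functions of the arrows at times in $[0,s)$ and $[s,\infty)$ respectively. Then $\E[fh]\ge\E[f]\E[h]$.
\end{LEM}

\begin{proof}
Given the clocks on $[0,s]$, the configuration $\eta_s$ is a permutation of $\eta_0$. So it is i.i.d.~and independent of these clocks. Given all clocks and uniform variables, every arrow is an increasing function of $\eta_s$. Hence $\E[f\mid\eta_s]$ and $\E[h\mid\eta_s]$ are increasing in $\eta_s$. Moreover $f$ and $h$ are conditionally independent given $\eta_s$. Now apply Harris' inequality for product measures.
\end{proof}

Together with \eqref{chain} this gives
\begin{equation}\label{super}
\P(X_{s+t}\ge x+y)\ge\P(X_s\ge x)\,\P(X_t\ge y).
\end{equation}

\subsection{Mixing estimates}

The swaps carry each value of $\eta$ along a \emph{trajectory}. Traced forwards or backwards from a given space-time point, a trajectory is a simple random walk of rate $\nu$. Thus
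\begin{equation}\label{srw}
\P(\text{it moves distance $d$ within time }t)\le2e^{-c\min\{d,d^2/t\}}.
\end{equation}

\begin{LEM}\label{lem:lateral}
There exist $C,c>0$, depending only on $\nu$, such that the following holds with $\err(W,t)=CWt\,e^{-c\min\{W,W^2/t\}}$. Let $W\ge4$ and $t\in\N$, and let $x_1,\dots,x_k\in\Z$ be at mutual distances at least $3W$. If each event $A_j$ depends only on the arrows in $[x_j-W,x_j+W]\times[0,t]$, then
\[\P(A_1\cap\dots\cap A_k)\le\prod_{j=1}^k\P(A_j)+k\err(W,t).\]
In particular,
\begin{equation}\label{tail}
\P(X_t^*\ge4kW)\le2\P(X_t^*\ge W)^k+2k\err(W,t).
\end{equation}
\end{LEM}

\begin{proof}
The intervals $I_j=[x_j-4W/3,x_j+4W/3]$ are disjoint. Define $A_j'$ in the same way as $A_j$, but using only the clocks of edges inside $I_j$. The events $A'_j$ are independent. Also $A_j$ and $A_j'$ agree unless the backward trajectory from some lattice point of $[x_j-W,x_j+W]\times[0,t]$ leaves $I_j$. By \eqref{srw} this has probability at most $\err(W,t)/2$, which proves the first claim.

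For \eqref{tail}, take even $x_j\in[4jW,4jW+2)$ for $0\le j<k$. If $X$ reaches $[4kW,\infty)$ by time $t$ then so does each $X^{x_j,0}$. Each of these paths therefore moves distance at least $W$ by time $t$, and the first claim applies to these $k$ events. The same argument works on the left.
\end{proof}

We turn to mixing in time. Let $P_t$ be the semigroup of $\eta$. Norms and inner products refer to the Bernoulli$(\rho)$ product measure, and $\|\cdot\|$ is the $L^2$ norm. The functions
\[\chi_S(\eta)=\prod_{x\in S}\frac{\eta(x)-\rho}{\sqrt{\rho(1-\rho)}},\qquad S\subset\Z\text{ finite},\]
form an orthonormal basis. For $f=\sum_S\hat f(S)\chi_S$, let $f_k$ be the sum of the terms with $|S|=k$. Tracing trajectories backwards gives $P_t\chi_S=\sum_{S'}p_t(S,S')\chi_{S'}$, where $p_t$ is the (symmetric) transition function of the exclusion process with $|S|$ particles. So $P_t$ is self-adjoint and acts separately on the $f_k$. This decomposition is also used in \cite{BGS}.

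We need two known inequalities. The first is Liggett's comparison with independent particles \cite[Chapter VIII, Proposition 1.7]{Lig}: for finite $S,J\subset\Z$,
\[\sum_{S'\subset J}p_t(S,S')\le\prod_{x\in S}\sum_{y\in J}p_t(\{x\},\{y\}).\]
Here $p_t(\{x\},\{y\})\le K/\sqrt t$ for some $K=K(\nu)$. The norm of a symmetric matrix with non-negative entries is at most its largest row sum. Therefore, if $f$ depends only on the sites in $J$,
\begin{equation}\label{level}
\langle f_k,P_tf_k\rangle\le\big(K|J|/\sqrt t\big)^k\|f_k\|^2 .
\end{equation}
The second is hypercontractivity \cite[Chapter 10]{OD}: there exists $\lambda_0=\lambda_0(\rho)>0$ such that for all $f$ depending on finitely many sites,
\begin{equation}\label{hyper}
\sum_{k\ge0}\lambda_0^k\|f_k\|^2\le\|f\|_{4/3}^2 .
\end{equation}

For $R\in\N$, call an event or function \emph{$R$-local} if it depends only on the arrows in $[-R,R]\times[0,R^2)$. Let $\sigma$ denote the clocks on $[0,R^2]$. Let $J=J(\sigma)$ be the set of sites whose trajectory, started at time $0$, visits $[-R,R]$ by time $R^2$. Given $\sigma$, an $R$-local function depends on $\eta_0$ only through the sites in $J$. By Minkowski's inequality and \eqref{srw},
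\begin{equation}\label{J}
\E[|J|^4]^{1/4}\le\sum_{x\in\Z}\P(x\in J)^{1/4}\le CR,
\end{equation}
with $C$ depending only on $\nu$.

\begin{LEM}\label{lem:trials}
Let $A$ be an $R$-local event of probability $q>0$. Let $A_j$ be its shift in time by $2jR^2$, and let $Z$ be the number of $j\in\{0,\dots,m-1\}$ for which $A_j$ occurs. Then $\P(Z\le mq/2)\le C(mq)^{-1/2}$.
\end{LEM}

\begin{proof}
Let $G(\eta)=\P(A\mid\eta_0=\eta)$ and $G^\sigma(\eta)=\P(A\mid\sigma,\eta_0=\eta)$, and let $q^\sigma$ be the mean of $G^\sigma$. Fix $u>0$ and put $\lambda=K|J|/\sqrt u$. If $\lambda\le\lambda_0$ then, since $0\le G^\sigma\le1$, \eqref{level} and \eqref{hyper} give
\[\|P_{u/2}(G^\sigma-q^\sigma)\|^2\le\sum_{k\ge1}\lambda^k\|G_k^\sigma\|^2\le\frac{\lambda}{\lambda_0}(q^\sigma)^{3/2}.\]
If $\lambda>\lambda_0$ then the left side is at most $q^\sigma\le(\lambda/\lambda_0)^4q^\sigma$. Take square roots and average over $\sigma$. By H\"older's inequality and \eqref{J},
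\begin{align*}
\|P_{u/2}(G-q)\|&\le C\,\E[\lambda^2]^{1/4}q^{3/4}+C\,\E[\lambda^4]^{1/2}q^{1/2}\\
&\le C(R^2/u)^{1/4}q^{3/4}+C(R^2/u)q^{1/2}.
\end{align*}
Reversing time shows that the same bound holds for $\tilde G(\eta)=\P(A\mid\eta_{R^2}=\eta)$. For $j\ge1$ and $u=(2j-1)R^2$, the Markov property and Cauchy--Schwarz now give
\[\P(A_0\cap A_j)-q^2=\langle\tilde G-q,P_u(G-q)\rangle\le Cj^{-1/2}q^{3/2}+Cj^{-2}q.\]
Hence $\Var(Z)\le Cmq+C(mq)^{3/2}$. The claim follows from Chebyshev's inequality if $mq\ge1$, and is trivial otherwise.
\end{proof}

The next lemma says that a prediction made far in advance hardly depends on the location for which it is made. Let $(\theta_zF)(\eta)=F(\eta(z+\cdot))$.

\begin{LEM}\label{lem:shift}
Let $H$ be $R$-local with $|H|\le1$, and let $F(\eta)=\E[H\mid\eta_0=\eta]$. Then for $z\in\Z$ and $0<g\le R^2$,
\[\|P_g(F-\theta_zF)\|\le C|z|R/g.\]
\end{LEM}

\begin{proof}
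Since $\theta_1$ is an isometry that commutes with $P_g$, we may take $z=1$. Fix $k\ge1$. The Dirichlet form of a function $f=f_k$ is
\[\mathcal E(f)=\frac\nu2\sum_{\{S,S'\}}\big(\hat f(S)-\hat f(S')\big)^2,\]
where the sum is over pairs of $k$-sets that differ by one nearest-neighbour move. We can go from $S$ to $S+1$ in $k$ such moves, by moving the points in order from right to left. Any one of these moves determines $S$. Thus Cauchy--Schwarz gives $\|f-\theta_1f\|^2\le(2k/\nu)\mathcal E(f)$. By the spectral theorem and the bound $xe^{-gx}\le1/g$, we also have $\mathcal E(P_gf)\le\langle f,P_gf\rangle/g$. So
\begin{equation}\label{shift1}
\|P_g(f-\theta_1f)\|^2\le\frac{2k}{\nu g}\langle f,P_gf\rangle .
\end{equation}

Apply this to $f=F^\sigma_k$, where $F^\sigma(\eta)=\E[H\mid\sigma,\eta_0=\eta]$. With $u=(eK|J|)^2$, \eqref{level} gives $\langle f,P_uf\rangle\le e^{-k}\|f\|^2$. It follows that
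\[\langle f,P_gf\rangle\le e^{-k\min\{1,g/u\}}\|f\|^2,\]
by monotonicity if $g\ge u$, and by Jensen's inequality for the spectral measure if $g<u$. Therefore $k\langle f,P_gf\rangle\le(1+u/g)\|f\|^2$. Summing \eqref{shift1} over $k$ gives
\[\|P_g(F^\sigma-\theta_1F^\sigma)\|\le C\big(g^{-1/2}+|J|/g\big).\]
Now average over $\sigma$, and use \eqref{J} and $g^{-1/2}\le R/g$.
\end{proof}

\subsection{From rare to typical displacements}

\begin{LEM}\label{lem:rare}
For all $y>0$, $R\in\N$ and $t\le R^2$,
\[\P\big(|X_t|\ge3y,\ X_t^*\le R\big)\le\frac{CR^2}{T(y)}.\]
\end{LEM}

\begin{proof}
Let $A$ be the event that there is a good path $(\Gamma_0,\dots,\Gamma_t)$ inside $[-R,R]$ with $\Gamma_0=0$ and $\Gamma_t\ge3y$. This event is $R$-local and increasing, and it contains $\{X_t\ge3y,X_t^*\le R\}$. We show that if $q=\P(A)>0$ then $T(y)\le CR^2/q$. This statement and its mirror image prove the lemma.

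Let $x_0=\lceil-y\rceil_0$ and $s_j=2jR^2$. Let $A_j$ be the shift of $A$ by $(x_0,s_j)$, and let $Z$ count the $j\in\{0,\dots,m-1\}$ for which $A_j$ occurs. By Lemma \ref{lem:trials} we can choose $m\le C/q$ such that $\P(Z\le mq/2)\le1/10$. We claim that $T(y)\le s_m$.

Suppose not. Then for $j<m$, each of the decreasing events
\[B_j=\{X_{s_j}<-y\},\qquad B_j'=\{D_{s_j+t,s_m}(2y)<-y\}\]
has probability at most $1/10$. The events $B_j$, $A_j$, $B_j'$ depend on the arrows in three consecutive time intervals. Two applications of Lemma \ref{lem:fkg} give
\[\P\big(A_j\cap(B_j\cup B_j')\big)\le q/5.\]
Let $Z'$ count the $j<m$ for which $A_j\cap(B_j\cup B_j')$ occurs. By Markov's inequality, $\P(Z'\ge mq/2)\le2/5$. So $\P(Z>Z')\ge1/2$.

If $Z>Z'$ then for some $j$, $A_j$ occurs while $B_j$ and $B_j'$ do not. In that case $X_{s_j}\ge x_0$. Lemma \ref{lem:order} gives $X_{s_j+t}\ge x_0+3y\ge2y$, and then \eqref{chain} gives $X_{s_m}\ge y$. Thus $\P(X_{s_m}\ge y)\ge1/2$, contrary to $T(y)>s_m$.
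\end{proof}

Taking $t=R=\lceil3y\rceil$ shows that $T(y)<\infty$ for every $y$, since the left side is then at least $p_\circ^t$. The next lemma allows us to drop the restriction $X_t^*\le R$ at scales where the walk is subdiffusive.

\begin{LEM}\label{lem:range}
Fix $\delta\in(0,1/10]$. If $R\in\N$ is sufficiently large and $T(R^{1-\delta})\ge R^{2+\delta}$, then $\P(X^*_{R^2}>R)\le CR^{-\delta/2}$.
\end{LEM}

\begin{proof}
Let $B=\lceil R^{\delta/4}\rceil$, and let $i_0\le8/\delta$ be the largest integer with $B^{i_0+1}\le R^2$. For $0\le i\le i_0$ put $R_i=R^{1-\delta/16}(\log R)^{3i}$. For large $R$ we have $3R^{1-\delta}\le R_i\le R/2$. We prove by induction on $i\le i_0$ that
\begin{equation}\label{ind}
\P(X^*_{B^i}>R_i)\le R^{-3}.
\end{equation}
This is trivial for $i=0$.

Assume \eqref{ind}, and let $u_i=\min\{B^{i+2},R^2\}$. By a union bound, with probability at least $1-R^{-1}$, every path $X^{x,jB^i}$ with $|x|\le R_i$ and $0\le j\le B^2$ stays within distance $R_i$ of $x$ for $B^i$ steps. Suppose that this happens and that $X^*_{u_i}>2R_i$. Then there is a first multiple $t\le u_i$ of $B^i$ with $|X_t|>R_i$, and it satisfies $X_t^*\le2R_i\le R$. There are at most $B^2$ choices of $t$. Lemma \ref{lem:rare} with $y=R^{1-\delta}$ therefore gives
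\begin{equation}\label{ind2}
\P(X^*_{u_i}>2R_i)\le R^{-1}+CB^2R^{-\delta}\le CR^{-\delta/2}.
\end{equation}

If $i<i_0$, apply \eqref{tail} with $W=3R_i$, $t=B^{i+1}$ and $k=\lceil(\log R)^2\rceil$. By \eqref{ind2}, $\P(X_t^*\ge W)\le1/2$. Also $t\le R^{2-\delta/4}$, so $W^2/t\ge R^{\delta/8}$. Both terms on the right of \eqref{tail} thus decay faster than any power of $R$. Since $4kW\le R_{i+1}$, we get \eqref{ind} for $i+1$.

Finally $u_{i_0}=R^2$, so \eqref{ind2} with $i=i_0$ proves the lemma.
\end{proof}

\subsection{Proof of Proposition \ref{prp:T}}\label{sec:var}

Suppose that for some $\vep\in(0,1]$ there are arbitrarily large integers $L$ with $T(L)\ge L^{2+3\vep}$. All limits below are taken along such $L$. We will find a scale at which the second moment of a sum of $N$ increments grows less than linearly in $N$, although the increments are positively correlated.

\medskip\noindent\emph{Choice of scale.}
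Put $a=2+\vep$. Let $\ell$ be the largest integer in $[1,L]$ with $T(\ell)\le L^\vep\ell^a$, and let $\tau=L^\vep\ell^a$. Such an $\ell$ exists because $T(1)=1$, and $\ell\to\infty$ because $T$ is finite. Since $\tau\le L^{2+2\vep}\le L^4$, we have $T(L)\ge\tau^{1+\vep/4}$. Hence
\begin{equation}\label{scale}
\ell^a\le\tau,\qquad T(\ell)\le\tau,\qquad T(y)\ge\tau\min\{(y/\ell)^a,\tau^{\vep/4}\}\quad\text{for }y>\ell.
\end{equation}

Let $\delta=\vep/10$, so that $(1-\delta)a\ge2+7\delta$. If $R=\tau^{1/2+o(1)}$, then $y=R^{1-\delta}$ eventually satisfies $y^a\ge R^{2+7\delta}>\tau\ge\ell^a$. So \eqref{scale} gives $T(y)\ge\min\{y^a,\tau^{1+\vep/4}\}\ge R^{2+\delta}$. By Lemma \ref{lem:range},
\begin{equation}\label{local}
\P(X^*_{R^2}>R)\to0\qquad\text{for any integers }R=\tau^{1/2+o(1)}.
\end{equation}

Now fix $N\in\N$ and set
\[b=T(\ell),\qquad g=\lceil\tau/\log\tau\rceil,\qquad t_k=k(g+b),\qquad R=\lceil\sqrt{2N\tau}\rceil.\]
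Then $t_N\le R^2$ for large $L$. By Lemma \ref{lem:rare}, \eqref{scale} and \eqref{local}, for each fixed $x>1$,
\begin{equation}\label{tight}
\max_{t\le R^2}\P(|X_t|\ge3x\ell)\le CNx^{-a}+o(1).
\end{equation}
We may therefore pass to a subsequence along which $(X_{t_k}/\ell)_{k=0}^N$ converges in law to some $(V_k)_{k=0}^N$, and $X_b/\ell$ converges in law to some $\xi$. Since $a>2$, these limits are square integrable. Integrating \eqref{tight}, and using the definition of $b$, we get
\begin{equation}\label{moments}
\E[V_N^2]\le C_aN^{2/a},\qquad\E[\xi^2]\ge1/10,
\end{equation}
where $C_a$ does not depend on $N$.

\medskip\noindent\emph{The gaps of length $g$ are negligible.}
We claim that
\begin{equation}\label{gap}
X_g/\ell\to0\quad\text{in probability}.
\end{equation}
If not then, up to taking mirror images, there is $\kappa>0$ such that $\P(X_g\ge\kappa\ell)\ge\kappa$ along a subsequence. With $j=\lceil6/\kappa\rceil$, \eqref{super} gives $\P(X_{jg}\ge6\ell)\ge\kappa^j$. Apply \eqref{local} and Lemma \ref{lem:rare} with $\lceil\sqrt{jg}\rceil$ in place of $R$. This gives $T(2\ell)\le Cjg\kappa^{-j}=o(\tau)$, contrary to \eqref{scale}.

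\medskip\noindent\emph{The increments are positively correlated.}
Let $1\le k\le N$, and let $f,h:\mathbb R\to[0,1]$ be Lipschitz and either both non-decreasing or both non-increasing. We claim that
\begin{equation}\label{pqd}
\E[f(V_{k-1})h(V_k-V_{k-1})]\ge\E[f(V_{k-1})]\,\E[h(\xi)].
\end{equation}
The two cases are mirror images, so we treat the first.

Write $s=t_{k-1}$, and fix $\kappa\in(0,1)$ and $M>3$. Let $Y=\kappa\ell\lfloor X_s/(\kappa\ell)\rfloor$. On the event $Q=\{|X_s|\le M\ell\}$, the variable $Y$ takes at most $2M/\kappa+2$ values. By \eqref{gap}, with probability $1-o(1)$ we have $D_{s,s+g}(y)\ge-\kappa\ell$ for all of these values $y$. When this and $Q$ both occur, two applications of \eqref{chain} give
\begin{equation}\label{incr}
X_{t_k}-X_s\ge D-2\kappa\ell,\qquad\text{where }D=D_{s+g,t_k}(Y-\kappa\ell).
\end{equation}

Let $H=h(X_b/\ell)\mathbf 1_{\{X_b^*\le R\}}$, which is $R$-local, and let $F(\eta)=\E[H\mid\eta_0=\eta]$. Let $\mathcal F_s$ be generated by $\eta$ and $X$ up to time $s$. The Markov property gives
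\[\E[h(D/\ell)\mid\mathcal F_s]\ge(P_g\theta_zF)(\eta_s),\qquad\text{where }z=\lceil Y-\kappa\ell\rceil_{s+g}.\]
On $Q$ there are boundedly many possible $z$, all of size $O(\ell)$. For each of them, Lemma \ref{lem:shift} and \eqref{scale} give
\[\|P_g(\theta_zF-F)\|=O(\ell R/g)=O(\tau^{1/a-1/2}\log\tau)=o(1).\]
It follows that
\begin{align*}
\E[\mathbf 1_Qf(X_s/\ell)h(D/\ell)]
&\ge\E[f(X_s/\ell)(P_gF)(\eta_s)]-\P(Q^c)-o(1)\\
&\ge\E\big[f(X_s/\ell)h(X^{0,s+g}_{t_k}/\ell)\big]-\P(Q^c)-o(1)\\
&\ge\E[f(X_s/\ell)]\,\E[h(X_b/\ell)]-\P(Q^c)-o(1).
\end{align*}
The second line uses \eqref{local} and the third uses Lemma \ref{lem:fkg}. Combine this with \eqref{incr} and the Lipschitz property of $h$. Letting $L\to\infty$, and then $\kappa\to0$ and $M\to\infty$, proves \eqref{pqd}.

\medskip\noindent\emph{Conclusion.}
Taking $f\equiv1$ in both cases of \eqref{pqd} shows that $V_k-V_{k-1}$ has the law of $\xi$. Taking $f$ and $h$ to be affine images of truncations of the identity then shows that $\Cov(V_{k-1},V_k-V_{k-1})\ge0$. Therefore
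\[\E[V_N^2]\ge N\Var(\xi)+N^2\E[\xi]^2\ge N\,\E[\xi^2].\]
Since $2/a<1$, this contradicts \eqref{moments} when $N$ is large. \qed

\subsection{Consequences}\label{sec:cons}

\begin{proof}[Proof of Theorem \ref{thm:lower}(a)]
By Proposition \ref{prp:T} it is enough to show that
\begin{equation}\label{persist}
T(y)\le n\quad\Longrightarrow\quad\P(|X_n|\ge y/16)\ge1/40.
\end{equation}
Let $q_t^-\le m_t\le q_t^+$ be quantiles of $X_t$ of orders $1/20$, $1/2$ and $19/20$. Let $w=\max_{t\le n}(q_t^+-q_t^-)$. By \eqref{super} and its mirror image, for every $t\le n$, each of the events $\{X_n\ge q_t^++m_{n-t}\}$ and $\{X_n\le q_t^-+m_{n-t}\}$ has probability at least $1/40$. So
\begin{equation}\label{spread}
\P(|X_n|\ge w/2)\ge1/40.
\end{equation}

Since $(19/20)^2>1/2$, the same inequalities give $q_s^-+q_t^-\le m_{s+t}\le q_s^++q_t^+$. Put $d_t=m_t-tm_n/n$ and $\Delta=\max_{t\le n}|d_t|$. Then $|d_{s+t}-d_s-d_t|\le2w$ whenever $s+t\le n$, and $d_n=0$. Thus $|d_t|\le\Delta/2+w$ for $t\le n/2$, and $|d_t|\le|d_{n-t}|+2w$ for $t>n/2$. It follows that $\Delta\le6w$.

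At $t=T(y)$ we have $y\le\max\{|q_t^-|,|q_t^+|\}\le|m_n|+7w$. If $|m_n|\ge y/8$ then \eqref{persist} is immediate. Otherwise $w\ge y/8$, and \eqref{spread} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lower}(b)]
Fix $\vep\in(0,1/2)$, and put $y=n^{1/2-\vep}$ and $R=\lceil n^{(1-\vep)/2}\rceil$. For large $n$ we have $4y\le R$, and $T(4y)\le R^2$ by Proposition \ref{prp:T}. Let $A$ be the event that the first exit of $X$ from $(-4y,4y)$ is on the right and occurs by time $R^2$. This event is $R$-local, and up to taking mirror images we may assume that $\P(A)\ge1/20$.

Choose an even $x_0\in[-2y,-y]$, and let $m=\lfloor n/(2R^2)\rfloor$. If $X_n^*<y$ then no shift of $A$ by $(x_0,2jR^2)$ with $0\le j<m$ occurs, since by Lemma \ref{lem:order} it would push $X$ to $2y$ or beyond. Lemma \ref{lem:trials} therefore gives $\P(X_n^*<n^{1/2-\vep})\le Cn^{-\vep/2}$. The claim follows from the Borel--Cantelli lemma along $n=2^i$ and the monotonicity of $X_n^*$.
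\end{proof}

\section{The symmetric case}\label{sec:upper}

We now prove Theorem \ref{thm:upper}, so we assume that $p_\circ=1-p_\bullet$. For even integers $L,t\ge4$, let $\pi(L,t)=\P(X_t^*\ge L)$. For even $x$ and $s$, let $E(x,s)$ be the event that $X^{x,s}$ moves distance $L$ within $t$ steps. It has probability $\pi(L,t)$ and depends only on the arrows in $[x-L,x+L]\times[s,s+t]$. By Lemma \ref{lem:order},
\begin{equation}\label{block}
\text{if $X_s\le x$ and $E(x,s)$ fails, then $X<x+L$ throughout $[s,s+t]$.}
\end{equation}

\subsection{Two recursive inequalities}

The first inequality reduces the probability at a small cost in speed. As in \cite{BHH}, we build a greedy barrier that is determined by its exceptional steps, and sum only over these.

\begin{LEM}\label{lem:greedy}
For every $\rho\in(0,1)$ and every integer $m\ge4$,
\[\pi\big(mL,(m-3)t\big)\le m^2\big(\pi(L,t)^2+\err(L,mt)\big).\]
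\end{LEM}

\begin{proof}
Set $j_0=0$. For $i=0,\dots,m-1$, call step $i$ \emph{exceptional} if $E(iL,j_it)$ occurs. Put $j_{i+1}=j_i$ in that case, and $j_{i+1}=j_i+1$ otherwise. By \eqref{block} and induction, $X<iL$ throughout $[0,j_it]$ for $1\le i\le m$. So if $X$ reaches $mL$ by time $(m-3)t$, there are at least four exceptional steps.

Let $i$ and $i'\ge i+3$ be the first and the fourth of them. Then $j_i=i$ and $j_{i'}=i'-3$, so both $E(iL,it)$ and $E(i'L,(i'-3)t)$ occur. For fixed $i,i'$, Lemma \ref{lem:lateral} bounds the probability of this by $\pi(L,t)^2+\err(L,mt)$. There are at most $m^2/2$ such pairs. The mirror image of this argument bounds the probability of reaching $-mL$.
\end{proof}

The second inequality reduces the speed at a cost in probability.

\begin{LEM}\label{lem:stall}
If $\rho=1/2$ and $\pi(L,t)\le1/4$, then for every integer $k\ge2$,
\[\pi\big((k-1)L,kt\big)\le4k\,\pi(L,t)+2(3/4)^{(k-1)/3}+2k\err(L,kt).\]
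\end{LEM}

\begin{proof}
Say that $j$ is a \emph{stall} if $E(jL,jt)$ fails and $X^{jL,jt}_{(j+1)t}\le jL$. By symmetry this has probability at least $1/2-\pi(L,t)\ge1/4$. It depends only on arrows within distance $L$ of $jL$. Lemma \ref{lem:lateral}, applied to the multiples of $3$, shows that the probability of having no stall in $\{0,\dots,k-2\}$ is at most $(3/4)^{(k-1)/3}+k\err(L,kt)$.

Suppose that there is a stall $j^*$ in this set, and that none of the $2k$ events $E(jL,jt)$, $E((j-1)L,jt)$ with $0\le j<k$ occurs. By \eqref{block}, $X<(j+1)L$ on $[jt,(j+1)t]$ for $j\le j^*$. The stall and Lemma \ref{lem:order} give $X_{(j^*+1)t}\le j^*L$. By \eqref{block} again, $X<jL$ on $[jt,(j+1)t]$ for $j^*<j<k$. Thus $X<(k-1)L$ throughout $[0,kt]$. The left side is handled by symmetry.
\end{proof}

\subsection{Proof of Theorem \ref{thm:upper}(a)}

Let $k=1000$, and put
\[\alpha=k(4k-4),\qquad\beta=k(4k-3),\qquad\gamma=\frac{\log\alpha}{\log\beta}\in(3/4,1).\]
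Choose an even $t_0\ge(4k^2)^4$ so large that for all $t\ge t_0$,
\begin{equation}\label{errsmall}
\err(W,t')\le t^{-3}\qquad\text{whenever }t^{3/4}\le W\le t^2\text{ and }t'\le t^{5/4}.
\end{equation}
Let $L_i=2t_0\alpha^i$ and $t_i=t_0\beta^i$. Then $t_i^{3/4}\le L_i\le2t_i$, and $L_i$ is a constant multiple of $t_i^\gamma$. We claim that at $\rho=1/2$,
\begin{equation}\label{pii}
\pi(L_i,t_i)\le k^{-5}\qquad\text{for all }i\ge0.
\end{equation}
For $i=0$ the left side is zero. If \eqref{pii} holds for $i$, then Lemma \ref{lem:stall} and \eqref{errsmall} give $\pi((k-1)L_i,kt_i)\le5k^{-4}$. Lemma \ref{lem:greedy} with $m=4k$ then gives
\[\pi(L_{i+1},t_{i+1})\le16k^2\big(25k^{-8}+t_i^{-3}\big)\le k^{-5}.\]

Given $n$, take the least $i$ with $t_i\ge n$. By \eqref{tail}, \eqref{errsmall} and \eqref{pii},
\[\P(X_n^*\ge4uL_i)\le2k^{-5u}+2n^{-2}\qquad\text{for integers }1\le u\le n.\]
Since $X_n^*\le n$, this gives $\E[(X_n^*)^2]\le CL_i^2\le Cn^{2\gamma}$. \qed

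\subsection{Proof of Theorem \ref{thm:upper}(b)}

We write $\pi_\rho$ to show the density, and constants no longer depend on $\rho$. Since $|v|\le1$ and $v(1/2)=0$, we may assume that $\vep=|\rho-1/2|$ is positive and small.

By Pinsker's inequality, the total variation distance between the Bernoulli$(\rho)$ and Bernoulli$(1/2)$ product measures on $j$ sites is at most $\vep\sqrt{2j}$. The event $\{X^*_{t_i}\ge L_i\}$ is $L_i$-local. Conditioning on the clocks and using \eqref{J} and \eqref{pii}, we get
\[\pi_\rho(L_i,t_i)\le k^{-5}+C_0\vep\sqrt{L_i}.\]
Fix the largest $i$ with $C_0\vep\sqrt{L_i}\le k^{-5}$. Then $L_i\ge c\vep^{-2}$ and $\pi_\rho(L_i,t_i)\le k^{-4}$.

Let $m_r=2^rk$. Starting from $(L_0',t_0')=(L_i,t_i)$, define
\[L'_{r+1}=m_rL'_r,\qquad t'_{r+1}=(m_r-3)t'_r.\]
For every $r$ we have $m_r\le(t_r')^{1/4}$ and $L_r'\ge(t_r')^{3/4}$. Also
\[\frac{L_r'}{t_r'}\le\frac{L_i}{t_i}\prod_{j\ge0}(1-3/m_j)^{-1}\le\frac{2L_i}{t_i}\le4.\]
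So \eqref{errsmall} gives $\err(L_r',m_rt_r')\le m_r^{-8}$. If $\pi_\rho(L_r',t_r')\le m_r^{-4}$, then by Lemma \ref{lem:greedy},
\[\pi_\rho(L'_{r+1},t'_{r+1})\le2m_r^{-6}\le m_{r+1}^{-4}.\]
Hence $\pi_\rho(L_r',t_r')\to0$. Since $X_n/n\to v(\rho)$ almost surely, we conclude that
\[|v(\rho)|\le\frac{2L_i}{t_i}\le CL_i^{-(1-\gamma)/\gamma}\le C\vep^{2(1-\gamma)/\gamma}.\]
This proves the claim. \qed

\begin{thebibliography}{99}

\bibitem{ABHS} W.~S. Arcanjo, R. Baldasso, M.~R. Hil\'ario and R.~S. dos Santos. Law of large numbers for ballistic random walks in dynamic random environments under lateral decoupling. arXiv:2205.00282.

\bibitem{AT} L. Avena and P. Thomann. Continuity and anomalous fluctuations in random walks in dynamic random environments: numerics, phase diagrams and conjectures. \emph{J. Stat. Phys.} 147, 2012.

\bibitem{BHKT} R. Baldasso, M.~R. Hil\'ario, D. Kious and A. Teixeira. Fluctuation bounds for symmetric random walks on dynamic environments via Russo--Seymour--Welsh. arXiv preprint, 2023.

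\bibitem{BHH} N. Beaton, M. Holmes and X. Huang. Chemical distance for the half-orthant model. arXiv:2401.03647.

\bibitem{BHT} O. Blondel, M.~R. Hil\'ario and A. Teixeira. Random walks on dynamical random environments with non-uniform mixing. \emph{Ann. Probab.} 48, 2020.

\bibitem{BGS} E.~I. Broman, C. Garban and J.~E. Steif. Exclusion sensitivity of Boolean functions. \emph{Probab. Theory Related Fields} 155, 2013.

\bibitem{CKR} G. Conchon-Kerjan, D. Kious and P.-F. Rodriguez. Sharp threshold for the ballisticity of the random walk on the exclusion process. arXiv:2409.02096.

\bibitem{CP} G. Conchon-Kerjan and T. Palaniappan. Law of large numbers for a random walk on dynamic environments with drift. arXiv:2605.26869.

\bibitem{HKT} M.~R. Hil\'ario, D. Kious and A. Teixeira. Random walk on the simple symmetric exclusion process. \emph{Comm. Math. Phys.} 379, 2020.

\bibitem{Huv} F. Huveneers. Response to a small external force and fluctuations of a passive particle in a one-dimensional diffusive environment. \emph{Phys. Rev. E} 97, 2018.

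\bibitem{HS} F. Huveneers and F. Simenhaus. Random walk driven by simple exclusion process. \emph{Electron. J. Probab.} 20, 2015.

\bibitem{JM} M. Jara and O. Menezes. Symmetric exclusion as a random environment: invariance principle. \emph{Ann. Probab.} 48, 2020.

\bibitem{Lig} T.~M. Liggett. \emph{Interacting Particle Systems}. Springer, 1985.

\bibitem{OD} R. O'Donnell. \emph{Analysis of Boolean Functions}. Cambridge University Press, 2014.

\bibitem{Sinai} Ya.~G. Sinai. The limiting behavior of a one-dimensional random walk in a random medium. \emph{Theory Probab. Appl.} 27, 1982.

\end{thebibliography}

\end{document}
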